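\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Xdm}{(\X,\sfd,\mm)}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\CD}{{\sf CD}}
\newcommand{\AVR}{{\sf AVR}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\sn}{{\rm sn}_k}
\newcommand{\cC}{\mathcal C_{k,N}}
\renewcommand{\d}{{\rm d}}
\newcommand{\eps}{\varepsilon}

\title[]{Two-point Bishop and rearrangement inequalities\\ under Ricci lower bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

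\begin{document}
\begin{abstract}
We prove that, under a lower Ricci bound, the part of a ball lying outside a second ball has at most the volume it has in the model space. This is an exact form in measure of Toponogov's hinge theorem. It holds in non-smooth spaces, and on manifolds it is equivalent to the Ricci bound.

We deduce a sharp two-point rearrangement inequality, a Kneser-Poulsen comparison for two balls, Hotelling's bound for tubes around curves and the sharp Morrey inequality for Riesz potentials. We also show that the opposite bound for tubes, weighted by the asymptotic volume ratio, is false.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
The decreasing rearrangement reduces a variational problem to a problem on a weighted interval. Under a lower Ricci bound this reduction is now well understood. It rests on the isoperimetric inequalities of \cite{CM17,Brendle,BK} and was developed in metric measure spaces by Mondino and Semola \cite{MS} and by Nobili and Violo \cite{NV}. It gives sharp constants when the extremals of the model problem are radial.

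Many problems involve two points instead of one, a modulus of continuity being the basic example. Their extremals have only an axis of symmetry, and their model is a weighted \emph{half-plane}. In space forms such problems are treated by polarization and by the Steiner and cap symmetrizations, see \cite{Baernstein}. These methods use reflections, which a curved space does not have.

A lower bound on the sectional curvature offers a substitute, since Toponogov's theorem compares the distances from two points with those in the model. This theorem fails under a Ricci bound. The known replacements are the excess estimate of Abresch and Gromoll \cite{AG}, the estimate of Dai and Wei \cite{DW} under a bound on the conjugate radius, and Colding's $L^2$-Toponogov theorem \cite{Colding} for almost maximal volume. Another substitute would be a measure preserving contraction from the model. Aryan, Han and Zhu \cite{AHZ} recently constructed one for two-spheres, but in higher dimensions it need not exist (see \cite{Aryan,AHZ}). For a different comparison with a higher dimensional model, concerning clusters, see \cite{LWWXZ}.

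\smallskip
The purpose of this note is:
\begin{itemize}
\item to prove an exact comparison for the joint distribution of two distance functions, in every dimension and assuming only a Ricci lower bound;
\item to identify the role of each assumption, and to test whether the comparison can be reversed as in the radial theory.
\end{itemize}

\subsection{A two-point comparison theory}
Fix $k\in\R$ and $N>1$. Let $\sn$ solve $\sn''+k\,\sn=0$ with $\sn(0)=0$, $\sn'(0)=1$. Set $D_k\coloneqq\pi/\sqrt k$ if $k>0$ and $D_k\coloneqq\infty$ otherwise. For a point $x$ of an $\RCD((N-1)k,N)$ space $\Xdm$ we write $\sfd_x\coloneqq\sfd(x,\cdot)$ and
\[
\Theta(x)\coloneqq\lim_{\rho\downarrow0}\frac{\mm(B_\rho(x))}{\omega_N\rho^N}\in(0,\infty],\qquad \omega_N\coloneqq\frac{\pi^{N/2}}{\Gamma(N/2+1)}.
\]
The space is \emph{non-collapsed} if $\mm=\mathcal H^N$. In that case $\Theta\le1$ everywhere \cite{DPG}. Complete $N$-manifolds with $\Ric\ge(N-1)k$ are examples.

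A bar will denote objects in the model space. If $N$ is an integer, the model can be taken to be the simply connected $N$-manifold of curvature $k$; see Section \ref{sec:model} for the general case. For model points $\bar x,\bar y$ at distance $\ell$ we put
\[
\cC(r,s,\ell)\coloneqq\bar\mm\big(B_r(\bar x)\setminus B_s(\bar y)\big).
\]

\begin{theorem}\label{thm:main}
Let $\Xdm$ be an $\RCD((N-1)k,N)$ space, let $x,y\in\X$ and $\ell\coloneqq\sfd(x,y)$. We have:
\begin{itemize}
\item[\rm i)] if $\Theta(x)<\infty$, $0<r\le s$ and $r+s\le D_k$, then
\begin{equation}\label{eq:main}
\mm\big(B_r(x)\setminus B_s(y)\big)\le\Theta(x)\,\cC(r,s,\ell);
\end{equation}
\item[\rm ii)] if $\X$ is non-collapsed, then for all $r,s>0$
\begin{equation}\label{eq:main nc}
\mm\big(B_r(x)\setminus B_s(y)\big)\le\cC(r,s,\ell).
\end{equation}
\end{itemize}
Moreover, suppose that equality holds in {\rm i)}. Then $\Delta\sfd_x=(N-1)\sn'(\sfd_x)/\sn(\sfd_x)$ in the sense of distributions on the open set
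\[
U\coloneqq\{0<\sfd_x<r,\ \sfd_y-\sfd_x>s-r\},
\]
which contains $B_r(x)\setminus(B_s(y)\cup\{x\})$. If $\X$ is a Riemannian $N$-manifold with its volume measure, then $U$ has constant sectional curvature $k$.
\end{theorem}

For disjoint balls this is Bishop's inequality. In general, a point $z\in B_r(x)\setminus B_s(y)$ is the end of a hinge with vertex $x$, sides $\ell$ and less than $r$, and opposite side at least $s$. Toponogov's theorem would compare each such hinge with the model one. Under a Ricci bound a single hinge can be too long, but the theorem says that the measure of the long hinges obeys the comparison with no error term.

The inequalities are sharp. For $k=0$, equality holds in \eqref{eq:main} on every product of $\R$ with a Euclidean metric measure cone, when $x$ and $y$ lie on the line of tips.

The two items have independent proofs. For i) we add the Laplacian comparisons for $\sfd_x$ and $\sfd_y$ with multipliers $\alpha,\beta\geq0$ depending on $(\sfd_x,\sfd_y)$. The obstacle is the angle $\langle\nabla\sfd_x,\nabla\sfd_y\rangle$, which a Ricci bound does not control. It cancels if $(\alpha,\beta)$ solves a hyperbolic system. This system is a form of the Euler-Poisson-Darboux equation which underlies \'Asgeirsson's mean value theorem \cite{Asg}, and the point is that its solution is non-negative. No information is used at points other than $x$ and $y$.

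For ii) we slide one ball onto the other and estimate the volume swept out. This idea is classical in space forms, in the work on Hotelling's tube formula \cite{Hotelling,JS} and on the Kneser-Poulsen problem \cite{Csikos}. On smooth manifolds it makes the proof elementary. Even so, we do not know of an earlier statement of \eqref{eq:main} or \eqref{eq:main nc} under a Ricci bound.

\subsection{Applications to geometric and functional inequalities}
We first give the functional form of Theorem \ref{thm:main}. By a \emph{kernel} we mean a non-increasing function $\kappa\colon(0,\infty)\to[0,\infty)$ that tends to zero at infinity.

\begin{theorem}\label{thm:rearr}
Let $\Xdm$ be an $\RCD((N-1)k,N)$ space, let $x,y\in\X$, and let $\bar x,\bar y$ be model points at distance $\sfd(x,y)$. Let $\Phi\colon[0,\infty)\to[0,\infty)$ be convex with $\Phi(0)=0$. We have:
\begin{itemize}
\item[\rm i)] if $\Theta(x),\Theta(y)<\infty$ and $\kappa$ is a kernel, vanishing on $(D_k/2,\infty)$ if $k>0$, then
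\[
\int\Phi\big(|\kappa(\sfd_x)-\kappa(\sfd_y)|\big)\,\d\mm\le\frac{\Theta(x)+\Theta(y)}2\int\Phi\big(|\kappa(\sfd_{\bar x})-\kappa(\sfd_{\bar y})|\big)\,\d\bar\mm;
\]
\item[\rm ii)] if $\X$ is non-collapsed, then for any two kernels $\kappa_1,\kappa_2$
\[
\int\Phi\big(|\kappa_1(\sfd_x)-\kappa_2(\sfd_y)|\big)\,\d\mm\le\int\Phi\big(|\kappa_1(\sfd_{\bar x})-\kappa_2(\sfd_{\bar y})|\big)\,\d\bar\mm.
\]
\end{itemize}
\end{theorem}

Next come two geometric consequences. We write $V(\rho)$ for the measure of a model ball of radius $\rho$.

\begin{theorem}\label{thm:geom}
Let $\Xdm$ be a non-collapsed $\RCD((N-1)k,N)$ space. Then:
\begin{itemize}
\item[\rm i)] if $x,y\in\X$ and $\bar x,\bar y$ are model points at distance $\sfd(x,y)$, then for all $r,s>0$
\begin{align*}
\mm(B_r(x)\cup B_s(y))&\le\bar\mm(B_r(\bar x)\cup B_s(\bar y)),\\
\mm(B_r(x)\cap B_s(y))&\ge\bar\mm(B_r(\bar x)\cap B_s(\bar y))-\big(V(r)-\mm(B_r(x))\big);
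\end{align*}
\item[\rm ii)] the $\rho$-neighborhood of any curve $\Gamma$ of length $L$ satisfies
\begin{equation}\label{eq:tube}
\mm(B_\rho(\Gamma))\le V(\rho)+\omega_{N-1}\,\sn(\rho)^{N-1}L,\qquad\forall\,\rho\in(0,D_k).
\end{equation}
\end{itemize}
\end{theorem}
The right-hand side of \eqref{eq:tube} is Hotelling's formula \cite{Hotelling}, and it is attained by segments in $\R^N$. We recall that the tube estimates of Heintze and Karcher \cite{HK} assume a sectional curvature bound in codimension greater than one.

The last application is a sharp Morrey inequality. For $0<\lambda<N$ and $f\in L^q(\mm)$ with bounded support, define the Riesz potential $I_\lambda f(x)\coloneqq\int\sfd_x^{\lambda-N}f\,\d\mm$. Let $q'$ be the conjugate exponent of $q$.

\begin{theorem}\label{thm:morrey}
Let $\Xdm$ be an $\RCD(0,N)$ space and let $q\in(1,\infty)$, $\lambda\in(0,N)$ satisfy $0<\lambda-N/q<1$. Set
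\[
M_{N,\lambda,q}\coloneqq\big\|\sfd_{\bar x}^{\lambda-N}-\sfd_{\bar y}^{\lambda-N}\big\|_{L^{q'}(\bar\mm)}<\infty,
\]
where $\bar x,\bar y$ are at distance one in the model with $k=0$. Then, for all $x,y\in\X$ of finite density and all $f$ as above,
\[
|I_\lambda f(x)-I_\lambda f(y)|\le M_{N,\lambda,q}\Big(\frac{\Theta(x)+\Theta(y)}2\Big)^{1/q'}\sfd(x,y)^{\lambda-N/q}\,\|f\|_{L^q(\mm)}.
\]
The constant is optimal for points on the line of tips of the product of $\R$ with a cone.
\end{theorem}
In particular, the sharp Euclidean constant is valid on every complete manifold with $\Ric\ge0$, whatever its volume growth.

\subsection{The assumptions and the opposite inequality}
For small balls, Bishop's inequality detects only the scalar curvature, and it holds in every normed space. The two-point inequality detects both the Ricci tensor and the Riemannian structure.

\begin{theorem}\label{thm:converse}
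Let $n\ge2$ be an integer and $N=n$.
\begin{itemize}
\item[\rm i)] A complete Riemannian $n$-manifold satisfies $\Ric\ge(n-1)k$ if and only if it satisfies \eqref{eq:main nc} for all $x,y$ and all $r\le s$.
\item[\rm ii)] Consider a norm on $\R^n$, with Lebesgue measure normalized so that the unit ball has measure $\omega_n$. Then \eqref{eq:main nc} holds with $k=0$ for all $x,y$ and $r=s=1$ if and only if the norm is Euclidean.
\end{itemize}
\end{theorem}
Normed spaces are $\CD(0,n)$, so Theorem \ref{thm:main} does not extend to $\CD$ spaces.

When $k=0$, Bishop's upper bound has a matching lower bound $\mm(B_\rho(x))\ge\AVR(\X)\,\omega_N\rho^N$, where $\AVR(\X)\coloneqq\lim_{\rho\to\infty}\mm(B_\rho(x))/(\omega_N\rho^N)$. The same factor governs the P\'olya-Szeg\H o inequality of \cite{NV}. It is then natural to expect a lower bound matching \eqref{eq:tube} for minimizing segments, since it is an identity along the line of tips of a product of $\R$ with a cone. This expectation is wrong.

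\begin{theorem}\label{thm:counter}
For every $n\ge4$ there exist a complete metric on $\R^n$ with $\Ric\ge0$ and $\AVR>0$, a minimizing segment $\Gamma$ of length $L$, and $R>0$ such that
\[
\vol(B_R(\Gamma))<\AVR\cdot\big(\omega_nR^n+\omega_{n-1}R^{n-1}L\big).
\]
\end{theorem}

We close by stating what is not achieved here. Our comparison is of Bishop type: it bounds integrals from above, and it gives no information at points of infinite density. We do not prove two-point lower bounds with the factor $\AVR(\X)$. Theorem \ref{thm:counter} rules out one of them. We leave open the sharp $\AVR$-versions of Morrey's inequality for Sobolev functions (see \cite{HS} for $\R^n$) and of Riesz's rearrangement inequality.

\section{Preliminaries: calculus on metric measure spaces}\label{sec:prel}
Throughout, $\Xdm$ is an $\RCD((N-1)k,N)$ space with ${\rm supp}(\mm)=\X$. It is proper and geodesic, with diameter at most $D_k$. On $(0,D_k)$ we set
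\[
h\coloneqq\sn^{N-1},\qquad H\coloneqq h'/h,\qquad\sigma\coloneqq N\omega_N,\qquad V(\rho)=\sigma\int_0^\rho h\,\d t.
\]

For Lipschitz functions the pairing $\langle\nabla u,\nabla v\rangle$ is bilinear and symmetric, and it satisfies the Cauchy-Schwarz inequality and the chain rule. Also $|\nabla\sfd_p|=1$ $\mm$-a.e.\ for every $p\in\X$. The Laplacian comparison \cite{Gigli,CM20} says that there is a non-negative Radon measure $\mu_p$ on $\{0<\sfd_p<D_k\}$ with
\begin{equation}\label{eq:lap}
\int\psi\,\d\mu_p=\int\big(H(\sfd_p)\psi+\langle\nabla\psi,\nabla\sfd_p\rangle\big)\,\d\mm
\end{equation}
for every Lipschitz $\psi$ compactly supported in that set.

By \cite{CM20}, $\mm$ disintegrates along the geodesics issuing from $p$, and on each of them the ratio between the density and $h$ is non-increasing. This has two consequences. First,
\begin{equation}\label{eq:bishop}
(\sfd_p)_\sharp\mm\le\Theta(p)\,\sigma h(t)\,\d t,
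\end{equation}
and spheres are $\mm$-negligible. Second, let $E$ be a closed set that is \emph{star-shaped} at $p$, meaning that it contains every minimizing geodesic from $p$ to a point of $E$. Then
\begin{equation}\label{eq:star}
\frac{\mm(E\cap\{a\le\sfd_p<b\})}{V(b)-V(a)}\le\frac{\mm(E\cap B_c(p))}{V(c)},\qquad 0<c\le a<b\le D_k.
\end{equation}
By the triangle inequality, $\sfd_q-\sfd_p$ is non-increasing along minimizing geodesics from $p$. Hence its superlevel sets are star-shaped at $p$, for every $q\in\X$.

We shall also use the stability and precompactness of $\RCD$ spaces under pointed measured Gromov-Hausdorff convergence \cite{GMS}. Finally, we need the splitting theorem \cite{Split}: an $\RCD(0,N)$ space containing a line is a metric measure product of that line with another space.

\section{The two-dimensional model}
\subsection{Definitions and notation}\label{sec:model}
Take the simply connected surface of curvature $k$ and a complete geodesic in it, called the \emph{axis}. The model is one of the two closed halves bounded by the axis, with the measure
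\[
\bar\mm\coloneqq c_N\,\sn\big({\rm dist}(\cdot,\text{axis})\big)^{N-2}\,\mathcal H^2.
\]
Model points such as $\bar x,\bar y$ are always taken on the axis. In polar coordinates $(\rho,\varphi)\in(0,D_k)\times(0,\pi)$ around any such point, the sine rule gives $\sn({\rm dist}(\cdot,\text{axis}))=\sn(\rho)\sin\varphi$. We can therefore choose $c_N$ so that
\begin{equation}\label{eq:polar}
\bar\mm=\sigma h(\rho)\,\d\rho\,\d\nu(\varphi),
\end{equation}
where $\nu$ is the probability measure proportional to $\sin^{N-2}\varphi\,\d\varphi$. For integer $N$ the pair $(\sfd_{\bar x},\sfd_{\bar y})$ has the same distribution as in the $N$-dimensional space form.

Integrating by parts in \eqref{eq:polar}, we see that in the model the right-hand side of \eqref{eq:lap} vanishes for $p$ on the axis. Moreover \eqref{eq:bishop} is an identity with $\Theta=1$.

\subsection{Construction of the multipliers}
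Let $0<r\le s$ with $r+s\le D_k$, and let $0<\eps<r/4$. Choose smooth monotone functions $f_\eps,g_\eps\colon\R\to[0,1]$ with
\[
f_\eps=1\text{ on }(-\infty,r-3\eps],\quad f_\eps=0\text{ on }[r-2\eps,\infty),\quad g_\eps=0\text{ on }(-\infty,s],\quad g_\eps=1\text{ on }[s+\eps,\infty).
\]
Below, the variables $a,b$ stand for the values of $\sfd_x,\sfd_y$.

\begin{proposition}\label{prop:mult}
There are smooth functions $\alpha,\beta\colon(0,D_k)\times\R\to[0,\infty)$ with the following properties.
\begin{itemize}
\item[\rm i)] Both vanish for $a\ge r$, and $\beta$ vanishes for $b$ outside a compact subset of $(0,D_k)$.
\item[\rm ii)] They solve
\begin{equation}\label{eq:system}
\partial_b\alpha+\partial_a\beta=0,\qquad\partial_a\alpha+H(a)\alpha+\partial_b\beta+H(b)\beta=-f_\eps(a)g_\eps(b).
\end{equation}
\item[\rm iii)] The function $h(a)\partial_b\alpha$ is bounded, and $h(a)\sup_b\beta(a,b)\to0$ as $a\downarrow0$.
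\item[\rm iv)] On each compact subset of $\{0<a<r,\ b-a>s-r\}$ we have $\alpha\ge c$ for all small $\eps$, with $c>0$ independent of $\eps$.
\end{itemize}
\end{proposition}
\begin{proof}
The idea is to solve first for $\gamma=\partial_b\alpha=-\partial_a\beta$. Applying $\partial_a\partial_b$ to the second equation in \eqref{eq:system} leads to
\begin{equation}\label{eq:gamma}
\partial_a\big(\partial_a\gamma+H(a)\gamma\big)-\partial_b\big(\partial_b\gamma+H(b)\gamma\big)=-f_\eps'(a)g_\eps'(b).
\end{equation}
In terms of $u=\sqrt{h(a)h(b)}\,\gamma$, this is the wave equation
\begin{equation}\label{eq:wave}
\partial_a^2u-\partial_b^2u=\big(Q(a)-Q(b)\big)u+S,\qquad S\coloneqq-\sqrt{h(a)h(b)}\,f_\eps'(a)g_\eps'(b)\ge0,
\end{equation}
where
\[
Q\coloneqq\frac{H^2}4-\frac{H'}2=\frac{N^2-1}{4\,\sn^2}-\frac{k(N-1)^2}4>0.
\]

\smallskip
\noindent\textsc{Existence and positivity}. Consider the triangle
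\[
\Lambda\coloneqq\{(a,b)\colon a>0,\ \ a+s-r+2\eps\le b\le r+s-\eps-a\}.
\]
It contains the support of $S$. Also, if $(a',b')\in\Lambda$, $a>0$ and $|b-b'|\le a'-a$, then $(a,b)\in\Lambda$. On $\Lambda$ we have $a<r$, and $b$ stays in a compact interval $J\subset(0,D_k)$.

Extend $Q(b)$ smoothly from $J$ to $\R$. Let $u$ be the smooth solution of \eqref{eq:wave} that vanishes for $a\ge r$, with $a$ as a backward time variable. By Duhamel's formula,
\begin{equation}\label{eq:duhamel}
u(a,b)=\frac12\int_a^r\int_{|b'-b|\le a'-a}\Big(\big(Q(a')-Q(b')\big)u(a',b')+S(a',b')\Big)\,\d b'\,\d a'.
\end{equation}
The solution is the limit of the Picard iterates starting from zero, and all iterates are supported in $\Lambda$. On $\Lambda$ we have $a\le b$ and $a+b\le D_k$. Hence $\sn(a)\le\sn(b)$, that is
\[
0\le Q(a)-Q(b)\le Q(a)\qquad\text{on }\Lambda.
\]
This is where the assumptions on $r$ and $s$ enter. All the iterates are therefore non-negative, so $u\ge0$ and $u$ is supported in $\Lambda$.

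Define $\gamma\coloneqq u/\sqrt{h(a)h(b)}$ on $\Lambda$ and $\gamma\coloneqq0$ elsewhere. Then $\gamma$ is smooth, non-negative and solves \eqref{eq:gamma}. Set
\[
\alpha(a,b)\coloneqq\int_{-\infty}^b\gamma(a,b')\,\d b',\qquad\beta(a,b)\coloneqq\int_a^{D_k}\gamma(a',b)\,\d a'.
\]
These functions are non-negative and satisfy i) and the first equation in \eqref{eq:system}. Let $E$ be the difference of the two sides of the second equation. By \eqref{eq:gamma} we have $\partial_a\partial_bE=0$. Since $E=0$ for $a\ge r$ and for $b\le0$, it vanishes identically. This proves ii).

\smallskip
\noindent\textsc{Estimates}. Let $C$ be a bound for $S$ and put $W(a)\coloneqq\sup_bu(a,b)$. From \eqref{eq:duhamel},
\[
W(a)\le\int_a^r(a'-a)\big(Q(a')W(a')+C\big)\,\d a'.
\]
By iteration $W\le Z$, where $Z''=QZ+C$ and $Z(r)=Z'(r)=0$. Write $Z=h^{-1/2}\zeta$. Since $(h^{-1/2})''=Qh^{-1/2}$, the equation becomes $(\zeta'/h)'=Ch^{-1/2}$. The function $h$ is increasing on $(0,r)$, because $r\le D_k/2$. Thus
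\[
|\zeta'(a)|=C\,h(a)\int_a^rh^{-1/2}\,\d t\le Cr\,h(r)^{1/2},
\]
and $\zeta$ is bounded. As $h$ is bounded away from zero on $J$, we get $\gamma\le C'/h(a)$. This is the first claim in iii). The second follows from $h(a)\int_a^rh^{-1}\,\d t\to0$ as $a\downarrow0$, which holds since $N>1$.

Finally, let $(a,b)$ range in a compact subset of $\{a>0,\ a+|b-s|<r\}$. For small $\eps$ the domain of integration in \eqref{eq:duhamel} contains the support of $S$. Hence $u(a,b)\ge\frac12\iint S$, and this lower bound tends to $\frac12\sqrt{h(r)h(s)}>0$ as $\eps\downarrow0$. Integrating in $b$ gives iv).
\end{proof}

\section{Two-point Bishop inequalities}
\subsection{Theory for points of finite density}
\begin{proof}[Proof of i) in Theorem \ref{thm:main} and of the equality case]
We may assume $\ell>0$. Let $\alpha,\beta$ be given by Proposition \ref{prop:mult}, and regard them as functions on $\X\setminus\{x\}$ by evaluating them at $(\sfd_x,\sfd_y)$. Put
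\[
F_\eps\coloneqq f_\eps(\sfd_x)g_\eps(\sfd_y),\qquad\vartheta\coloneqq\langle\nabla\sfd_x,\nabla\sfd_y\rangle\in[-1,1].
\]
We denote by $\bar F_\eps$ the analogue of $F_\eps$ in the model. For small $\eta>0$ let $\chi(t)\coloneqq\min\{1,(t/\eta-1)^+\}$.

\smallskip
\noindent\textsc{The inequality}. By i) in Proposition \ref{prop:mult}, we can test \eqref{eq:lap} with $\chi(\sfd_x)\alpha$ for $p=x$ and with $\chi(\sfd_x)\beta$ for $p=y$. The sum of the two right-hand sides is
\[
\int\chi(\sfd_x)\Big(\partial_a\alpha+H(\sfd_x)\alpha+\partial_b\beta+H(\sfd_y)\beta+(\partial_b\alpha+\partial_a\beta)\vartheta\Big)\,\d\mm+\int\chi'(\sfd_x)(\alpha+\beta\vartheta)\,\d\mm.
\]
By \eqref{eq:system}, the angle disappears from the first integral and we obtain
\begin{equation}\label{eq:identity}
\int\chi(\sfd_x)F_\eps\,\d\mm+\int\chi(\sfd_x)\alpha\,\d\mu_x+\int\chi(\sfd_x)\beta\,\d\mu_y=\int\chi'(\sfd_x)(\alpha+\beta\vartheta)\,\d\mm.
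\end{equation}

Set $A(t)\coloneqq h(t)\alpha(t,\ell)\ge0$. Where $\chi'(\sfd_x)\ne0$ we have $|\sfd_y-\ell|\le\sfd_x\le2\eta$. So iii) in Proposition \ref{prop:mult} gives there
\[
\alpha+\beta\vartheta=\frac{A(\sfd_x)+o(1)}{h(\sfd_x)},
\]
where $o(1)\to0$ uniformly as $\eta\downarrow0$, for fixed $\eps$. By \eqref{eq:bishop}, the right-hand side of \eqref{eq:identity} is at most
\[
\Theta(x)\,\sigma\int\chi'A\,\d t+o(1).
\]

Now repeat the computation in the model, for points $\bar x,\bar y$ at the same distance $\ell$. There the two measures in \eqref{eq:lap} vanish and \eqref{eq:bishop} is an identity. Hence
\[
\int\chi(\sfd_{\bar x})\bar F_\eps\,\d\bar\mm=\sigma\int\chi'A\,\d t+o(1).
\]
We combine the last two displays with \eqref{eq:identity} and let $\eta\downarrow0$. Since $\alpha,\beta\ge0$, monotone convergence yields
\begin{equation}\label{eq:remainder}
\int F_\eps\,\d\mm+\int\alpha\,\d\mu_x+\int\beta\,\d\mu_y\le\Theta(x)\int\bar F_\eps\,\d\bar\mm.
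\end{equation}
As $\eps\downarrow0$, $F_\eps$ converges to the indicator function of $\{\sfd_x<r,\ \sfd_y>s\}$ and is dominated by it. The same holds in the model. Spheres are negligible, so \eqref{eq:main} follows.

\smallskip
\noindent\textsc{Equality case}. If equality holds in \eqref{eq:main}, then \eqref{eq:remainder} forces $\int\alpha\,\d\mu_x\to0$ as $\eps\downarrow0$. By iv) in Proposition \ref{prop:mult}, $\mu_x$ vanishes on every compact subset of $U$. This is the claimed identity for $\Delta\sfd_x$.

On a manifold, elliptic regularity shows that $\sfd_x$ is smooth in $U$, so $U$ contains no cut point of $x$. Bochner's formula gives in $U$
\[
0=|\nabla^2\sfd_x|^2+H'(\sfd_x)+\Ric(\nabla\sfd_x,\nabla\sfd_x)\ge\frac{H(\sfd_x)^2}{N-1}+H'(\sfd_x)+(N-1)k=0.
\]
Therefore $\nabla^2\sfd_x=\frac{\sn'}{\sn}(\sfd_x)\,(g-\d\sfd_x\otimes\d\sfd_x)$ in $U$. Since $U\cup\{x\}$ is star-shaped at $x$, we can integrate this identity along the geodesics from $x$. In polar coordinates we find $g=\d\rho^2+\sn(\rho)^2g_{\mathbb S^{N-1}}$ on $U$.
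\end{proof}

\begin{remark}
The proof used only the first order calculus, the Laplacian comparison at $x$ and at $y$, and \eqref{eq:bishop} at $x$. In particular it did not use Bochner's inequality, except in the smooth equality case.
\end{remark}

\subsection{Theory for non-collapsed spaces}
The following lemma bounds the rate at which a moving ball loses mass.

\begin{lemma}\label{lem:rate}
Let $\X$ be non-collapsed, let $(p_t)_{t\in[0,\ell]}$ be a unit speed minimizing geodesic, and let $\rho\colon(0,\ell)\to(0,D_k)$ be $C^1$. Put $B^t\coloneqq B_{\rho(t)}(p_t)$. Then for every $t\in(0,\ell)$
\begin{equation}\label{eq:rate}
\limsup_{\delta\downarrow0}\frac{\mm(B^t\setminus B^{t+\delta})}\delta\le\sigma h(\rho(t))\int\big(\cos\varphi-\rho'(t)\big)^+\,\d\nu(\varphi).
\end{equation}
In the model, for a geodesic along the axis, the limit exists and equality holds.
\end{lemma}
\begin{proof}
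Write $p=p_t$, $q=p_{t+\delta}$, $\rho=\rho(t)$ and $v=\rho'(t)$. In the model, $\sfd_q=\sfd_p+\delta\cos\varphi+o(\delta)$ uniformly near $\{\sfd_p=\rho\}$, where $\varphi$ is measured from the direction opposite to $q$. The last claim then follows from \eqref{eq:polar}.

In $\X$, consider the closed star-shaped sets $E_a\coloneqq\{\sfd_q-\sfd_p\ge a\delta\}$ for $a\in\R$. We claim that
\begin{equation}\label{eq:blow}
\limsup_{R\uparrow\infty}\ \limsup_{\delta\downarrow0}\frac{\mm(E_a\cap B_{R\delta}(p))}{V(R\delta)}\le\nu(\{\cos\varphi\ge a\}).
\end{equation}
Along any sequence $\delta\downarrow0$, a subsequence of $(\X,\sfd/\delta,\mm/\delta^N,p)$ converges to a pointed $\RCD(0,N)$ space. In the limit, the ball of radius $\tau$ around the base point has measure $\Theta(p)\omega_N\tau^N$ for every $\tau$. Since $p$ is an interior point of the geodesic, the geodesic converges to a line through the base point. The point $q$ converges to a point of this line at distance one from the base point.

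By the splitting theorem the limit is a product $\R\times Y$. Denote by $\xi$ the distance in $Y$ from its base point, and by $\mm_Y$ the measure of $Y$. Integrating the Gaussians $e^{-\tau\sfd_p^2}$ over the product gives
\[
\int_Ye^{-\tau\xi^2}\,\d\mm_Y=\Theta(p)(\pi/\tau)^{(N-1)/2},\qquad\forall\,\tau>0.
\]
By uniqueness of Laplace transforms, $\xi_\sharp\mm_Y$ is $\Theta(p)$ times the corresponding measure in $\R^{N-1}$. So the joint distribution of $(\sfd_p,\sfd_q)$ in the limit is $\Theta(p)\le1$ times the Euclidean one. As $E_a$ is defined by a closed condition, the inner upper limit in \eqref{eq:blow} is at most the fraction of $B_R(0)\subset\R^N$ on which $|z+e_1|-|z|\ge a$. Letting $R\uparrow\infty$ proves \eqref{eq:blow}.

Now fix $\eta>0$. For small $\delta$ we have $\rho(t+\delta)\ge\rho+(v-\eta)\delta$. If $z\in B^t\setminus B^{t+\delta}$ and $\sfd_p(z)=\rho-b\delta$, then $b>0$ and $z\in E_{v-\eta+b}$. Thus
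\[
B^t\setminus B^{t+\delta}\subset\bigcup_{j\ge0}E_{v+(j-1)\eta}\cap\{\rho-(j+1)\eta\delta\le\sfd_p<\rho-j\eta\delta\}.
\]
Since $E_a=\varnothing$ for $a>1$, the number of non-empty terms is bounded independently of $\delta$. Apply \eqref{eq:star} with $c=R\delta$ to each term, and then \eqref{eq:blow}. The left-hand side of \eqref{eq:rate} is therefore at most
\[
\sigma h(\rho)\sum_{j\ge0}\eta\,\nu\big(\{\cos\varphi\ge v+(j-1)\eta\}\big).
\]
As $\eta\downarrow0$, the sum tends to $\int(\cos\varphi-v)^+\,\d\nu$.
\end{proof}

\begin{proof}[Proof of ii) in Theorem \ref{thm:main}]
We may assume $r,s\le D_k$ and, by \eqref{eq:bishop}, that $\ell>0$. Three cases are immediate.
\begin{itemize}
\item If $s\ge r+\ell$, the set is empty.
\item If $r+s\le\ell$, then $\cC(r,s,\ell)=V(r)$ and we use \eqref{eq:bishop} at $x$.
\item If $r+s+\ell\ge2D_k$, then $\cC(r,s,\ell)=V(D_k)-V(s)$ and we use \eqref{eq:bishop} at $y$.
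\end{itemize}
In the remaining cases $\ell<D_k$. Let $\bar p_t$ be the unit speed geodesic from $\bar x$ to $\bar y$. We choose a smooth function $\rho$ with $\rho(0)=r$ and $\rho(\ell)=s$ such that the model balls $\bar B^t\coloneqq B_{\rho(t)}(\bar p_t)$ have the following property:
\begin{equation}\label{eq:once}
\text{for every $z$, the function $t\mapsto\mathbf 1_{\bar B^t}(z)$ is monotone on $[0,\ell]$.}
\end{equation}

If $r\ge s+\ell$, take $\rho$ affine, so that the balls are nested. Otherwise $r,s,\ell$ are the sides of a non-degenerate model triangle $\bar x\bar yz_0$, and we take $\rho(t)\coloneqq\sfd(z_0,\bar p_t)$. To check \eqref{eq:once}, let $G\coloneqq\int_0^{\,\cdot}\sn\,\d t$. By the cosine rule, the function
\[
w(t)\coloneqq G(\sfd(z,\bar p_t))-G(\rho(t))
\]
solves $w''+kw=0$. Since $\ell<D_k$, either $w\equiv0$ or $w$ has at most one zero in $[0,\ell]$, and that zero is simple. As $z\in\bar B^t$ exactly when $w(t)<0$, property \eqref{eq:once} holds.

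Let $(p_t)$ be a minimizing geodesic from $x$ to $y$, and let $B^t$ be as in Lemma \ref{lem:rate}. Set
\[
m(t)\coloneqq\mm(B^0\setminus B^t),\qquad\bar m(t)\coloneqq\bar\mm(\bar B^0\setminus\bar B^t).
\]
Both functions vanish at $0$, and both are Lipschitz by \eqref{eq:bishop}. We always have $m(t+\delta)-m(t)\le\mm(B^t\setminus B^{t+\delta})$. In the model this is an equality, by \eqref{eq:once}. Lemma \ref{lem:rate} then gives $m'\le\bar m'$ a.e., and so $m(\ell)\le\bar m(\ell)$. This is \eqref{eq:main nc}.
\end{proof}

\section{Proofs: geometric and functional inequalities}
\begin{proof}[Proof of Theorem \ref{thm:rearr}]
There is a non-negative measure $\pi_\Phi$ on $[0,\infty)$ with $\Phi(u)=\int(u-c)^+\,\d\pi_\Phi(c)$. For $u,v,c\ge0$ we also have
\[
(u-v-c)^+=\int_0^\infty\mathbf 1_{\{u>t+c\}}\mathbf 1_{\{v\le t\}}\,\d t.
\]
For $t>0$ let $r_i(t)<\infty$ be the length of the interval $\{\kappa_i>t\}$. Since spheres are negligible, Tonelli's theorem gives
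\[
\int\Phi\big((\kappa_1(\sfd_x)-\kappa_2(\sfd_y))^+\big)\,\d\mm=\iint\mm\big(B_{r_1(t+c)}(x)\setminus B_{r_2(t)}(y)\big)\,\d t\,\d\pi_\Phi(c).
\]
The same formula holds in the model.

In case ii) we apply \eqref{eq:main nc} under the integral, or \eqref{eq:bishop} if $r_2(t)=0$. We then add the inequality obtained by exchanging $(x,\kappa_1)$ and $(y,\kappa_2)$.

In case i) we have $\kappa_1=\kappa_2$, so that $r_1(t+c)\le r_2(t)\le D_k/2$ and \eqref{eq:main} applies. The positive part is thus bounded by $\Theta(x)$ times its model value. Likewise the negative part is bounded by $\Theta(y)$ times its model value. The two model values coincide by symmetry, and the conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
For i), use \eqref{eq:main nc} and \eqref{eq:bishop} in the identities
\begin{align*}
\mm(B_r(x)\cup B_s(y))&=\mm(B_s(y))+\mm(B_r(x)\setminus B_s(y)),\\
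\mm(B_r(x)\cap B_s(y))&=\mm(B_r(x))-\mm(B_r(x)\setminus B_s(y)).
\end{align*}

For ii), fix $\rho'\in(\rho,D_k)$ and $\delta<\rho'-\rho$. Choose consecutive points $p_0,\dots,p_j$ dividing $\Gamma$ into arcs of length at most $\delta$. The balls $B_{\rho'}(p_i)$ cover $B_\rho(\Gamma)$. Hence, by \eqref{eq:main nc},
\[
\mm(B_\rho(\Gamma))\le V(\rho')+\sum_{i=1}^j\cC\big(\rho',\rho',\sfd(p_i,p_{i-1})\big).
\]
We have $\sigma\int(\cos\varphi)^+\,\d\nu=\omega_{N-1}$. So the model case of Lemma \ref{lem:rate} gives $\cC(\rho',\rho',\ell)=\ell\,(\omega_{N-1}h(\rho')+o(1))$ as $\ell\downarrow0$. Since $\sum_i\sfd(p_i,p_{i-1})\le L$, we conclude by letting $\delta\downarrow0$ and then $\rho'\downarrow\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:morrey}]
The constant $M_{N,\lambda,q}$ is finite. Indeed $(N-\lambda)q'<N$ gives integrability near the two poles, and $(N-\lambda+1)q'>N$ gives it at infinity.

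Apply i) in Theorem \ref{thm:rearr} with $\kappa(t)=t^{\lambda-N}$ and $\Phi(u)=u^{q'}$. By scaling in the model,
\[
\big\|\sfd_x^{\lambda-N}-\sfd_y^{\lambda-N}\big\|_{L^{q'}(\mm)}\le M_{N,\lambda,q}\Big(\frac{\Theta(x)+\Theta(y)}2\Big)^{1/q'}\sfd(x,y)^{\lambda-N/q}.
\]
H\"older's inequality gives the estimate.

Suppose now that $x,y$ lie on the line of tips of the product of $\R$ with a cone. Then $(\sfd_x,\sfd_y)_\sharp\mm=\Theta(x)\,(\sfd_{\bar x},\sfd_{\bar y})_\sharp\bar\mm$ and $\Theta(y)=\Theta(x)$. The last display is then an equality, and optimality follows by duality.
\end{proof}

\section{Proofs: the assumptions and the opposite inequality}
\subsection{Necessity of the assumptions}
\begin{proof}[Proof of Theorem \ref{thm:converse}]
i) One implication is Theorem \ref{thm:main}. For the other, fix a point $x$, a unit vector $e$ at $x$, a small $r>0$ and $v\in(0,1)$. Take $y=\exp_x(-\delta e)$ and $s=r+v\delta$. Let $J(t,\xi)$ be the volume density in polar coordinates at $x$. The first variation formula gives
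\[
\sfd_y(\exp_x(t\xi))=t+\delta\langle\xi,e\rangle+o(\delta),
\]
uniformly for unit $\xi$ and $t$ near $r$. Dividing \eqref{eq:main nc} by $\delta$ and letting $\delta\downarrow0$, we obtain
\[
\int_{\mathbb S^{n-1}}\big(\langle\xi,e\rangle-v\big)^+\big(J(r,\xi)-h(r)\big)\,\d\xi\le0.
\]
As $v\uparrow1$ the weight concentrates at $e$, so $J(r,e)\le h(r)$. The expansion $J(r,e)=r^{n-1}\big(1-\frac16\Ric(e,e)r^2+O(r^3)\big)$ then gives $\Ric(e,e)\ge(n-1)k$.

ii) Euclidean norms give equality. Conversely, let $K$ be the unit ball of the norm. After a dilation we may assume that its standard Lebesgue measure is $|K|=\omega_n$. For $\xi\in\partial K$,
\[
\lim_{\delta\downarrow0}\frac{|K\setminus(K+\delta\xi)|}\delta=|\xi|\,\mathcal H^{n-1}(K|\xi^\perp),
\]
where $K|\xi^\perp$ is the orthogonal projection of $K$. The right-hand side is the support function of the projection body $\Pi K$ at $\xi$. By \eqref{eq:main nc} it is at most $\omega_{n-1}$, which means that $K\subset\omega_{n-1}(\Pi K)^\circ$.

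Petty's projection inequality \cite{Petty} states that $|K|^{n-1}|(\Pi K)^\circ|\le(\omega_n/\omega_{n-1})^n$, with equality only for ellipsoids. Therefore
\[
\omega_n=|K|\le\omega_{n-1}^n|(\Pi K)^\circ|\le\omega_n.
\]
Equality must hold in Petty's inequality, so $K$ is an ellipsoid.
\end{proof}

\subsection{Failure of the lower bound for tubes}
We use doubly warped metrics of the kind introduced by Kasue and Washio \cite{KW}. Their axis is longer than the parallel curves far from it, so a tube around the axis has less volume than its length suggests.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $m\coloneqq n-2\ge2$ and $\eps\in(0,1/4]$. Define
\[
w(\rho)\coloneqq(1+\rho^2)^{-1/4},\qquad f\coloneqq1-\eps+\eps w,\qquad\phi(\rho)\coloneqq\int_0^\rho f\,\d t.
\]
On $\R\times\R^{n-1}$ consider
\[
g\coloneqq f(\rho)^2\,\d z^2+\d\rho^2+\phi(\rho)^2g_{\mathbb S^m}.
\]
This metric is smooth, because $f$ is even and $f(0)=1$. It satisfies $(1-\eps)^2g_0\le g\le g_0$, where $g_0$ is the Euclidean metric, so it is complete.

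\smallskip
\noindent\textsc{Curvature and volume growth}. Since $\phi'=f$, the eigenvalues of the Ricci tensor are
\[
-\frac{f''}f-m\frac{f'}\phi\quad\text{along }\partial_z\text{ and }\partial_\rho,\qquad-2\frac{f'}\phi+(m-1)\frac{1-f^2}{\phi^2}\quad\text{along }\mathbb S^m.
\]
The second is non-negative, as $f'\le0$ and $f\le1$. For the first, a direct computation gives $w''\le\frac32|w'|/\rho$. Using $f\ge3/4$ and $\phi\le\rho$, we get $f''/f\le2|f'|/\rho\le m|f'|/\phi$. Hence $\Ric\ge0$.

Let $g_\infty\coloneqq(1-\eps)^2\d z^2+\d\rho^2+(1-\eps)^2\rho^2g_{\mathbb S^m}$. We have $g\ge g_\infty$, and the ratio of the two metrics tends to one as $\rho\to\infty$, uniformly in $z$. Each region $\{\rho\le\rho_1\}$ has linear volume growth. So $g$ and $g_\infty$ have the same asymptotic volume ratio, namely
\[
\AVR=(1-\eps)^{n-2}.
\]

\smallskip
\noindent\textsc{The tube}. Let $\Gamma\coloneqq\{\rho=0,\ 0\le z\le L\}$ and $R\coloneqq16(n-1)^2$. The tube $B_R(\Gamma)$ lies in $\{\rho<R\}$. Its part in the slab $\{0\le z\le L\}$ therefore has volume at most
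\[
L\,(n-1)\omega_{n-1}\int_0^Rf\phi^m\,\d\rho=L\,\omega_{n-1}\phi(R)^{n-1}.
\]
The rest lies in two Euclidean half-balls of radius $R/(1-\eps)$, so its volume is at most $\omega_nR^n(1-\eps)^{-n}$.

Since $\int_0^Rw\,\d\rho\le2\sqrt R$, we have
\[
\phi(R)^{n-1}\le R^{n-1}\Big(1-\eps+\frac{\eps}{2(n-1)}\Big)^{n-1}=R^{n-1}\Big(1-\big(n-\tfrac32\big)\eps+O(\eps^2)\Big).
\]
For fixed $L$, as $\eps\downarrow0$ we obtain
\[
\vol(B_R(\Gamma))-\AVR\cdot\big(\omega_nR^n+\omega_{n-1}R^{n-1}L\big)\le\eps\Big((2n-2)\omega_nR^n-\tfrac12\omega_{n-1}R^{n-1}L\Big)+O(\eps^2).
\]
We fix $L$ so large that the bracket on the right is negative. The desired inequality then holds for all small $\eps$.

It remains to check that $\Gamma$ is minimizing. It is a unit speed geodesic, being contained in the fixed point set of the rotations of $\R^{n-1}$. As $\eps\downarrow0$ the metric $g$ converges smoothly to $g_0$ on compact sets. Thus, for small $\eps$, the exponential map at the origin is $C^1$-close to the identity on the ball of radius $2L$, and it is injective there. So $\Gamma$ is the only geodesic of length at most $L$ between its endpoints, and it is minimizing.
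\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} {\sc U.~Abresch and D.~Gromoll}, {\em On complete manifolds with nonnegative Ricci curvature}, J. Amer. Math. Soc., 3 (1990).

\bibitem{Aryan} {\sc S.~Aryan}, {\em Spectral obstructions to contracting transport maps on curved spaces}. arXiv:2605.24705, 2026.

\bibitem{AHZ} {\sc S.~Aryan, B.-X.~Han, and Z.-N.~Zhu}, {\em Contracting transport maps on Riemannian manifolds}. arXiv:2607.27711, 2026.

\bibitem{Asg} {\sc L.~\'Asgeirsson}, {\em \"Uber eine Mittelwertseigenschaft von L\"osungen homogener linearer partieller Differentialgleichungen 2.\ Ordnung mit konstanten Koeffizienten}, Math. Ann., 113 (1937).

\bibitem{Baernstein} {\sc A.~Baernstein, II}, {\em Symmetrization in analysis}, Cambridge University Press, 2019.

\bibitem{BK} {\sc Z.~M. Balogh and A.~Krist\'aly}, {\em Sharp isoperimetric and Sobolev inequalities in spaces with nonnegative Ricci curvature}, Math. Ann., 385 (2023).

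\bibitem{Brendle} {\sc S.~Brendle}, {\em Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math., 76 (2023).

\bibitem{CM17} {\sc F.~Cavalletti and A.~Mondino}, {\em Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds}, Invent. Math., 208 (2017).

\bibitem{CM20} {\sc F.~Cavalletti and A.~Mondino}, {\em New formulas for the Laplacian of distance functions and applications}, Anal. PDE, 13 (2020).

\bibitem{Colding} {\sc T.~H. Colding}, {\em Shape of manifolds with positive Ricci curvature}, Invent. Math., 124 (1996).

\bibitem{Csikos} {\sc B.~Csik\'os}, {\em On the volume of the union of balls}, Discrete Comput. Geom., 20 (1998).

\bibitem{DW} {\sc X.~Dai and G.~Wei}, {\em A comparison-estimate of Toponogov type for Ricci curvature}, Math. Ann., 303 (1995).

\bibitem{DPG} {\sc G.~De~Philippis and N.~Gigli}, {\em Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math., 5 (2018).

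\bibitem{Split} {\sc N.~Gigli}, {\em The splitting theorem in non-smooth context}. arXiv:1302.5555, 2013.

\bibitem{Gigli} {\sc N.~Gigli}, {\em On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc., 236 (2015).

\bibitem{GMS} {\sc N.~Gigli, A.~Mondino, and G.~Savar\'e}, {\em Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows}, Proc. Lond. Math. Soc., 111 (2015).

\bibitem{HK} {\sc E.~Heintze and H.~Karcher}, {\em A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup., 11 (1978).

\bibitem{Hotelling} {\sc H.~Hotelling}, {\em Tubes and spheres in $n$-spaces, and a class of statistical problems}, Amer. J. Math., 61 (1939).

\bibitem{HS} {\sc R.~Hynd and F.~Seuffert}, {\em Extremal functions for Morrey's inequality}, Arch. Ration. Mech. Anal., 241 (2021).

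\bibitem{JS} {\sc I.~Johnstone and D.~Siegmund}, {\em On Hotelling's formula for the volume of tubes and Naiman's inequality}, Ann. Statist., 17 (1989).

\bibitem{KW} {\sc A.~Kasue and T.~Washio}, {\em Growth of equivariant harmonic maps and harmonic morphisms}, Osaka J. Math., 27 (1990).

\bibitem{LWWXZ} {\sc C.~Lu, G.~Wang, G.~Wang, C.~Xia, and X.~Zhang}, {\em L\'evy-Gromov isoperimetric inequalities for clusters}. arXiv:2612.38858, 2026.

\bibitem{MS} {\sc A.~Mondino and D.~Semola}, {\em Polya-Szego inequality and Dirichlet $p$-spectral gap for non-smooth spaces with Ricci curvature bounded below}, J. Math. Pures Appl., 137 (2020).

\bibitem{NV} {\sc F.~Nobili and I.~Y. Violo}, {\em Fine P\'olya-Szeg\H o rearrangement inequalities in metric spaces and applications}. arXiv preprint, 2024.

\bibitem{Petty} {\sc C.~M. Petty}, {\em Isoperimetric problems}, in Proceedings of the Conference on Convexity and Combinatorial Geometry, University of Oklahoma, 1971.
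\end{thebibliography}
\end{document}
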